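\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\mathcal{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Osc}{Osc}

\title{\bf The weak energy identity for $\alpha$-harmonic maps\\ from manifolds of any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $u_k$ be smooth $\alpha_k$-harmonic maps from an $m$-dimensional manifold into a closed manifold, with $\alpha_k\to1$ and bounded $\alpha_k$-energy. The energy concentrates on an $(m-2)$-rectifiable set, with a density $\Theta$. We prove that almost everywhere on this set
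$$\Theta=\sum_{j=1}^{n_0}\mu_j^2e^{-\tau_j}E(v^j),\qquad 0\le\tau_j\le\log\mu_j .$$
Here the $v^j$ are the bubbles on a typical two-dimensional slice, $\lambda_k^j$ are their scales, $\mu_j=\lim(\lambda_k^j)^{2-2\alpha_k}$, and $\tau_j$ measures the variation of $u_k$ along the concentration set. For $m=2$ we have $\tau_j=0$, which gives the weak energy identity of Li and Wang. For every $m\ge3$ we give examples with any prescribed $\mu_1>1$ and $\tau_1\in[0,\log\mu_1]$. So the two-dimensional formula fails in higher dimensions, and it does so even for maps into the round $S^2$.
\end{abstract}

\section{Introduction}

Let $(M,g)$ be a smooth Riemannian manifold of dimension $m\ge2$ without boundary, and let $N\subset\R^K$ be a closed submanifold. For $u:M\to N$ and $\alpha\ge1$ put
$$E(u)=\int_M|\nabla u|^2dV_g,\qquad E_\alpha(u)=\int_M(1+|\nabla u|^2)^\alpha dV_g .$$
A critical point of $E_\alpha$ is an $\alpha$-harmonic map. We consider smooth $\alpha_k$-harmonic maps $u_k$ with
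\begin{equation}\label{hyp}
\alpha_k\to1,\qquad \sup_kE_{\alpha_k}(u_k)<\infty,
\end{equation}
and ask how much energy is lost in the limit.

When $m=2$, Sacks and Uhlenbeck \cite{SU} showed that a subsequence converges away from finitely many points, where harmonic spheres bubble off. Li and Wang \cite{LW1} computed the energy $\Theta$ which concentrates at such a point. If the bubbles $v^j$ form at the scales $\lambda_k^j$ and $\mu_j=\lim(\lambda_k^j)^{2-2\alpha_k}$, their weak energy identity reads
\begin{equation}\label{LW}
\Theta=\sum_j\mu_j^2E(v^j).
\end{equation}
The bubble $v^j$ carries the energy $\mu_jE(v^j)$, and the rest lies on the necks. All $\mu_j$ equal $1$ under an entropy condition (Lamm \cite{La}), when $N$ is a round sphere (Li and Zhu \cite{LZ}), and when $N$ is homogeneous (Bayer and Roberts \cite{BR}), but not in general \cite{LW2}. Recently Di Matteo and Lamm \cite{DL} extended \eqref{LW} to the approximation of $n$-harmonic maps on $n$-manifolds, assuming only a bound on the $n$-energy. In all these results the energy concentrates at points.

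When $m\ge3$, the energy concentrates on a set of codimension two. For stationary harmonic maps, Lin \cite{Lin} proved that this set is rectifiable. The density is a sum of energies of harmonic spheres, as shown by Lin and Rivi\`ere \cite{LR} for round spheres as targets and by Naber and Valtorta \cite{NV2} for all targets. These theorems concern $\alpha=1$, where the necks carry no energy. In this paper we show that \eqref{LW} is false for $m\ge3$, and we find the identity which replaces it.

Assume \eqref{hyp}. After passing to a subsequence (Proposition \ref{limit}), there is a closed $(m-2)$-rectifiable set $\Sigma$ such that $u_k\to u_0$ in $C^1_{loc}(M\setminus\Sigma)$ and, as measures,
\begin{equation}\label{defect}
(1+|\nabla u_k|^2)^{\alpha_k}dV_g\to(1+|\nabla u_0|^2)dV_g+\Theta\,\Ha^{m-2}|_\Sigma .
\end{equation}
At a point $p$ where $\Sigma$ has an approximate tangent plane, take normal coordinates $z=(x,y)\in\R^2\times\R^{m-2}$ in which this plane is $L=\{x=0\}$. By \emph{slices} at $p$ we mean discs
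$$D_k=\{(x,y_k):|x|<s_k\},\qquad |y_k|<s_k,\quad s_k\to0,\quad s_k^{\alpha_k-1}\to1 .$$
A \emph{bubble} on $D_k$ is a nonconstant harmonic map $v:S^2=\R^2\cup\{\infty\}\to N$, together with points $z_k\in D_k$ and scales $\lambda_k=o(s_k)$, such that $u_k(z_k+\lambda_kz)\to v(x)$ in $C^1_{loc}$ away from finitely many planes parallel to $L$. Two bubbles are \emph{distinct} if
$$\frac{\lambda_k}{\lambda_k'}+\frac{\lambda'_k}{\lambda_k}+\frac{|z_k-z_k'|}{\lambda_k}\to\infty .$$
A family of pairwise distinct bubbles is \emph{complete} if no subsequence has a bubble distinct from all its members.

We need one more quantity, the \emph{twist}
$$\tw_k(z,r)=\frac{2\alpha_k\min_P\int_{B_r(z)}(1+|\nabla u_k|^2)^{\alpha_k-1}|\nabla_Pu_k|^2}{\int_{B_r(z)}(1+|\nabla u_k|^2)^{\alpha_k}} .$$
Here $P$ runs over the $(m-2)$-dimensional subspaces of $\R^m$, and $|\nabla_Pu|^2=\sum|du(\xi_i)|^2$ for an orthonormal basis $\xi_i$ of $P$. The basis, the ball and the measure are Euclidean. To a bubble $(v^j,z_k^j,\lambda_k^j)$ we attach the numbers
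$$\mu_j=\lim_{k\to\infty}(\lambda_k^j)^{2-2\alpha_k},\qquad
\tau_j=\lim_{k\to\infty}\int_{\lambda_k^j}^{s_k}\tw_k(z_k^j,r)\frac{dr}r .$$
Our main result is the following.

\begin{thm}\label{main}
Let $u_k:M\to N$ be smooth $\alpha_k$-harmonic maps satisfying \eqref{hyp} and \eqref{defect}. For $\Ha^{m-2}$-almost every $p\in\Sigma$ there are, along a subsequence, slices $D_k$ at $p$ with a complete family of bubbles $v^1,\dots,v^{n_0}$, such that $1\le\mu_j<\infty$, $0\le\tau_j\le\log\mu_j$, and
\begin{equation}\label{id}
\Theta(p)=\lim_{k\to\infty}\int_{D_k}(1+|\nabla u_k|^2)^{\alpha_k}dx=\sum_{j=1}^{n_0}\mu_j^2e^{-\tau_j}E(v^j).
\end{equation}
Moreover, these slices are typical. Let $s_k\to0$ sufficiently slowly and let $\beta<1$. For large $k$ there are sets $G_k\subset\{|y|<s_k\}$ of relative measure at least $\beta$ such that every choice of $y_k\in G_k$ has a subsequence with the above properties.
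\end{thm}

\begin{rem}
If $m=2$, the twist is zero and \eqref{id} is \eqref{LW}. We therefore assume $m\ge3$ in the proofs. If $\alpha_k\equiv1$, then $\mu_j=1$ and $\tau_j=0$, and we recover the identity of \cite{NV2} for smooth maps. We do not use that identity.
\end{rem}

\begin{cor}\label{cor}
In Theorem \ref{main} the following hold.

1) $\sum_j\mu_jE(v^j)\le\Theta(p)\le\sum_j\mu_j^2E(v^j)$. In particular, $\Theta(p)=\sum_jE(v^j)$ exactly when all $\mu_j=1$.

2) If $(\alpha_k-1)\int_M(1+|\nabla u_k|^2)^{\alpha_k}\log(1+|\nabla u_k|^2)\,dV_g\to0$, the slices can be chosen so that $\Theta(p)=\sum_jE(v^j)$.

3) If $N$ is homogeneous, then $\tau_j=\log\mu_j$ for all $j$, and $\Theta(p)=\sum_j\mu_jE(v^j)$.
\end{cor}

The range of $\tau_j$ in Theorem \ref{main} is optimal, and so are both bounds in 1).

\begin{thm}\label{ex}
Let $m\ge3$ and $M=S^2\times T^{m-2}$. There is a metric on $N=S^1\times S^2$ with the following property. For all $\mu>1$ and $\tau\in[0,\log\mu]$ there are smooth $\alpha_k$-harmonic maps $u_k:M\to N$ satisfying \eqref{hyp} and \eqref{defect}, with $\Sigma\neq\emptyset$ and $\Theta\equiv8\pi\mu^2e^{-\tau}$. The slices of Theorem \ref{main} carry exactly one bubble, and
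$$E(v^1)=8\pi,\qquad\mu_1=\mu,\qquad\tau_1=\tau .$$
If $\tau=\log\mu$, one can replace $N$ by the round $S^2$.
\end{thm}

Thus the identities for $E_\alpha$ in \cite{LZ} and \cite{BR} also fail when $m\ge3$. In the examples the bubble rotates rapidly as one moves along $\Sigma$. The $\alpha$-energy tends to enlarge a bubble. In dimension two this is balanced by the neck, while in higher dimensions it can also be balanced by the rotation.

The proof of Theorem \ref{main} rests on the approximate equation
$$r\partial_r\log F\approx 2\alpha-2-\tw$$
for the energy $F(r)$ of a disc of radius $r$ in a slice. A neck may extend over about $1/(\alpha-1)$ dyadic scales, and the best approximating plane changes with the scale. We show by compactness that the error is small compared with a quantity $\Delta(r)$, whose integral over all scales is bounded by the monotonicity formula.

Several tools are borrowed. The choice of slices by maximal functions follows \cite{Lin} and \cite{LR}. Lemma \ref{flat}(b) is a form of the best-plane estimate of \cite{NV1}. Lemma \ref{cz} is a form of Allard's constancy lemma \cite{A}, and Step 3 in Section 4 is the harmonic approximation familiar from his regularity theory. The blow-up of a neck to $\vec a\log|x|$ comes from \cite[Proposition 4.1]{LW1}, and the use of Killing fields on necks from \cite{LZ} and \cite{BR}.

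\section{Preliminary}

As in \cite{LW1}, rescaling leads to smooth critical points $u$ of $\int(b^2+|\nabla_gu|^2)^\alpha dV_g$ with $0<b\le1$. We work in coordinates, denote the Euclidean metric by $g_0$, and set
$$\ep=2\alpha-2,\qquad w=(b^2+|\nabla_gu|^2)^{\alpha-1},\qquad \e=(b^2+|\nabla_gu|^2)^{\alpha},$$
$$S(\xi,\xi')=2\alpha w\,du(\xi)\cdot du(\xi').$$
We may assume $\ep\le1/2$. The form $S$ is nonnegative, and $|S|\le C\e$. Its Euclidean trace on a subspace $P$ is written $\tr_PS$. The map $u(z_0+rz)$ is critical for the parameter $rb$ and the metric $g_{ij}(z_0+rz)$. This rescaling multiplies $\e$ and $S_{ij}$ by $r^{2+\ep}$, so it preserves the twist $\min_P\int\tr_PS/\int\e$. The Euler--Lagrange equation gives
\begin{equation}\label{eq}
|\Delta_gu|\le C\ep|\nabla_g^2u|+C|\nabla_gu|^2 .
\end{equation}
We write $\omega$ for the volume of the unit ball of $\R^{m-2}$, and $\Ha_L=\Ha^{m-2}|_L$. The index $k$ is often omitted.

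\subsection{Variational formula and small energy estimate}

Variations of the domain give $\dv_g(\e g-S)=0$. Hence, where $|g-g_0|+|\partial g|\le\kappa$ with $\kappa$ small,
\begin{gather}
\partial_j\e=\partial_i(S_{ij}+R_{ij})+R_j,\qquad |R_{ij}|+|R_j|\le C\kappa\e,\label{stat}\\
\tr S=(2+\ep)(\e-b^2w)+O(\kappa)\e,\qquad w\le1+\e.\label{trace}
\end{gather}
Testing with the field $r\partial_r$ on small geodesic balls gives the monotonicity formula
\begin{equation}\label{mono0}
\frac d{dr}\Big(e^{Cr}r^{2+\ep-m}\int_{B^g_r}\e\,dV_g\Big)\ge r^{2+\ep-m}\int_{\partial B^g_r}S(\partial_r,\partial_r),
\end{equation}
since the term $b^2w$ has a favourable sign. If $g$ is $C^2$-close to $g_0$ on $B_2(z)$, it follows that
\begin{equation}\label{mono}
\sup_{r\le1}r^{2+\ep-m}\int_{B_r(z)}\e+\int_{B_1(z)}\frac{S_{z'}(z'-z,z'-z)}{|z'-z|^{m-\ep}}dz'\le C\int_{B_2(z)}\e .
\end{equation}
Indeed $z'-z=r\partial_r+O(r^2)$, and the resulting error is bounded by the first term.

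\begin{lem}\label{reg}
There are $\theta_0>0$, $\alpha_0>1$ and $C$, depending only on $m$ and $N$, with the following property. If $g$ is $C^2$-close to $g_0$ on $B_1$, $1\le\alpha\le\alpha_0$ and $\int_{B_1}\e\le\theta_0$, then
$$\|\nabla u\|_{W^{1,2m}(B_{1/4})}\le C\|\nabla u\|_{L^2(B_1)} .$$
\end{lem}

\begin{proof}
On a ball where $|\nabla u|\le16$, an interior estimate of this form follows from \eqref{eq} and the $L^q$ theory, because the term $\ep|\nabla^2u|$ can be absorbed. To bound the gradient we argue as in \cite{Sc}. Let $(\frac12-|z|)|\nabla u(z)|$ attain its maximum over $\overline B_{1/2}$ at $z_0$, and suppose the maximum exceeds $2$. Rescale at $z_0$ by the factor $|\nabla u(z_0)|^{-1}$. The new map has gradient at most $2$ on $B_1$ and equal to $1$ at the origin. By the first sentence its energy on $B_1$ is at least a constant $c>0$. By \eqref{mono} this energy is at most $C\theta_0$, a contradiction for small $\theta_0$. So $|\nabla u|\le16$ on $B_{3/8}$.
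\end{proof}

Put $\theta_1=\theta_0/(2\omega)$. The next statement is proved as for harmonic maps \cite{Lin}.

\begin{pro}\label{limit}
Under \eqref{hyp}, a subsequence satisfies \eqref{defect}. The set $\Sigma$ is closed, $(m-2)$-rectifiable and of locally finite $\Ha^{m-2}$-measure, and $u_k\to u_0$ in $C^1_{loc}(M\setminus\Sigma)$. At $\Ha^{m-2}$-almost every $p\in\Sigma$ the blow-ups of the limit measure converge to $\Theta(p)\Ha_L$, with $\Theta(p)\ge\theta_1$.
\end{pro}

\begin{proof}
Let $\sigma$ be a limit of $\e_kdV_g$. By \eqref{mono0}, $e^{Cr}r^{2-m}\sigma(B^g_r(p))$ is monotone in $r$. So the density $\Theta(p)=\lim_{r\to0}\sigma(B_r^g(p))/(\omega r^{m-2})$ exists and is locally bounded. If $\Theta(p)<\theta_1$, then Lemma \ref{reg} gives $C^1$ compactness near $p$, and $\Theta=0$ there. Thus $\Sigma=\{\Theta>0\}=\{\Theta\ge\theta_1\}$ is closed and has locally finite $\Ha^{m-2}$-measure. Off $\Sigma$ we have $\sigma=(1+|\nabla u_0|^2)dV_g$, and this part of $\sigma$ has density zero $\Ha^{m-2}$-almost everywhere. By Preiss' theorem \cite{P}, a Radon measure in Euclidean space with positive finite $(m-2)$-density almost everywhere is rectifiable. We apply it to $\sigma|_\Sigma$ after an isometric embedding of $M$. The remaining assertions are the standard properties of rectifiable measures.
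\end{proof}

\subsection{Concentration on a plane}

We call a sequence of critical points \emph{normalized} if its domains exhaust $\R^m$, $g_k\to g_0$ in $C^2_{loc}$, $\alpha_k\to1$, $b_k\to0$, and $\e_k$ is bounded in $L^1_{loc}$. For a ball $B$ put
$$\K(z,z')=\e(z)\,S_{z'}(z'-z,z'-z),\qquad J(B)=\int_B\int_B\frac{\K(z,z')}{|z-z'|^{m-1}}\,dz\,dz' .$$
For an affine map $\ell:\R^{m-2}\to\R^2$, let $\tr_\ell S$ be the trace of $S$ along the graph $x=\ell(y)$.

\begin{lem}\label{flat}
Let a normalized sequence satisfy $\e_kdz\to\theta\Ha_L$ with $\theta>0$.

(a) $\nabla u_k\to0$ locally uniformly off $L$, and $S_kdz\to\theta\,\Pi\,\Ha_L$, where $\Pi$ is the quadratic form $|x|^2$.

(b) Let $B$ be a ball of radius $s$ centred on $L$. For large $k$ there are affine maps $\ell_k\to0$ with
$$\int_B|x-\ell_k(y)|^2\e_k+s^2\int_B\tr_{\ell_k}S_k\le C(m,\theta)\,s\,J_k(B).$$
\end{lem}

\begin{proof}
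(a) The first claim follows from Lemma \ref{reg}. Any limit $\bar S$ of $S_kdz$ is nonnegative and supported on $L$, and it has trace $2\theta\Ha_L$ by \eqref{trace}. Testing \eqref{stat} with the fields $\psi(z)x^i\partial_{x^j}$ shows that the $xx$-block of $\bar S$ is $\theta\delta_{ij}\Ha_L$. This block exhausts the trace, so the other blocks vanish.

(b) Let $\bar z$ be the barycentre of $\e\,dz$ on $B$. Let $\gamma_1\ge\dots\ge\gamma_m$ be the eigenvalues of $\int_B(z-\bar z)\otimes(z-\bar z)\e\,dz$, with orthonormal eigenvectors $\xi_i$. Expanding $z'-z=(z'-\bar z)-(z-\bar z)$ gives
$$\sum_i\gamma_i\int_BS(\xi_i,\xi_i)\le\int_B\int_B\K\le(2s)^{m-1}J(B).$$
The plane through $\bar z$ spanned by $\xi_1,\dots,\xi_{m-2}$ tends to $L$, so it is the graph of some $\ell_k\to0$. For large $k$ we have $\gamma_i\ge cs^m$ if $i\le m-2$. By (a) we have $\int_BS(\xi_i,\xi_i)\ge cs^{m-2}$ if $i>m-2$. Finally, $\gamma_{m-1}+\gamma_m$ is the integral of the squared distance to the plane against $\e\,dz$. The estimate follows.
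\end{proof}

\subsection{A constancy lemma}

For a function $\Phi$ on $\R^{m-2}$, let $(\Phi)_r(y)$ be its mean over the ball of radius $r$ about $y$.

\begin{lem}\label{cz}
Let $\Phi,Q_{ij},h_j\in C_c^\infty(\R^{m-2})$ satisfy $\partial_j\Phi=\partial_iQ_{ij}+h_j$. Then, for all $r,t>0$,
$$\big|\{|\Phi-(\Phi)_r|>t\}\big|\le Ct^{-1}\big(\|Q\|_{L^1}+r\|h\|_{L^1}\big).$$
\end{lem}

\begin{proof}
Average the identity $h_j(y)-h_j(y-\xi)=\partial_i\int_0^1\xi_ih_j(y-t\xi)dt$ over $|\xi|<r$. We get $h_j-(h_j)_r=\partial_iH_{ij}$ with $\|H\|_{L^1}\le Cr\|h\|_{L^1}$. Hence $\Phi-(\Phi)_r$ is a sum of second order Riesz transforms of the entries of $Q-(Q)_r+H$. These operators are of weak type $(1,1)$.
\end{proof}

\section{The proof of Theorem \ref{main}}

Fix a point $p$ as in the last sentence of Proposition \ref{limit}, and write $\Theta=\Theta(p)$. If $s_k\to0$ sufficiently slowly, then $s_k^{\ep_k}\to1$, and $u_k(s_kz)$ is a normalized sequence with
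$$\e_kdz\to\Theta\Ha_L .$$
This rescaling does not change $\mu_j$, $\tau_j$ or the limit in \eqref{id}. From now on $u_k$ denotes the rescaled map, so the slices have radius $1$.

\subsection{The choice of the slices}

Let $\Omega=\{|x|<2,\ |y|<2\}$ and $Y=\{|y|<1\}$. For $|y|<2$ put
$$\Phi_k(y)=\int_{|x|<2}\e_k\,dx,\qquad T_k(y)=\int_{|x|<2}\tr_LS_k\,dx,$$
and extend both functions by zero. By Lemma \ref{flat}(a), $\eta_k=\|T_k\|_{L^1}+1/k\to0$. Let
$$d_k(z)=\sup\{d\le1:\ d|\nabla u_k|\le1\text{ on }B_d(z)\}$$
and $\Omega(y,r)=\{(x',y')\in\Omega:|y'-y|<r\}$. For $y\in Y$ and $0<r\le1$ define
\begin{align*}
W_k(y,r)={}&r^{\ep+1-m}\int_{\Omega(y,r)}\int_{B_r(z)}\frac{\K_k(z,z')}{|z-z'|^{m-1}}\,dz'dz\\
&+\eta_k^{-1}r^{2-m}\int_{\Omega(y,r)\cap\{r<d_k<4r\}}\tr_LS_k .
\end{align*}

Next, choose $0\le\zeta\le1$ in $C_c^\infty(\Omega)$ with $\zeta=1$ where $|x|,|y|\le3/2$. Choose $\phi\ge0$ in $C_c^\infty(\{|x|<1\})$ with $\sum_{n\in\mathbb Z^2}\phi(x-n)=1$. Put
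\begin{gather*}
\Phi_{k,n,r}(y)=\int\zeta\,\phi(x/r-n)\,\e_k\,dx,\\
\Osc_k(y,r)=\min\Big\{1,\ \sup_n\big|\Phi_{k,n,r}(y)-(\Phi_{k,n,r})_r(y)\big|\Big\}.
\end{gather*}
We denote the Hardy--Littlewood maximal operator on $\R^{m-2}$ by $\mathcal M$.

\begin{lem}\label{good}
For each $\beta<1$ there are $C_0$ and, for large $k$, sets $G_k\subset Y$ with $|G_k|\ge\beta|Y|$, such that every choice of $y_k\in G_k$ satisfies
\begin{align}
&\int_{|x|<1}\e_k(x,y_k)dx\to\Theta,\tag{G1}\\
&\mathcal M\Phi_k(y_k)\le C_0,\qquad \mathcal MT_k(y_k)\to0,\tag{G2}\\
&\int_0^1W_k(y_k,r)\frac{dr}r\le C_0,\tag{G3}\\
&\ep_k\int_0^1r^{\ep_k}\Osc_k(y_k,r)\frac{dr}r\to0.\tag{G4}
\end{align}
The expression in (G4) is read as $0$ if $\ep_k=0$.
\end{lem}

\begin{proof}
A sequence which converges in measure converges uniformly outside sets of measure $o(1)$. So for the three limits it is enough to prove convergence in measure on $Y$. The weak $(1,1)$ inequality for $\mathcal M$ gives (G2). By Fubini's theorem and \eqref{mono},
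$$\int_Y\int_0^1W_k\frac{dr}r\,dy\le C\int_\Omega\int_{B_1(z)}\frac{\K_k(z,z')}{|z-z'|^{m-\ep}}dz'dz+C\eta_k^{-1}\|T_k\|_{L^1}\le C .$$
Chebyshev's inequality then gives (G3).

Let $\chi=\zeta\phi(x/r-n)$, and let $j$ be the index of a $y$-variable. Multiply \eqref{stat} by $\chi$ and integrate in $x$. Then $\Phi_{k,n,r}$ satisfies the hypothesis of Lemma \ref{cz} with
$$Q_{ij}=\int\chi(S_{ij}+R_{ij})dx,\qquad
h_j=\int\Big(\e\,\partial_j\chi+\chi R_j-\sum_{i=1}^m(S_{ij}+R_{ij})\partial_i\chi\Big)dx .$$
We have $|S_{ij}|\le C(\e\tr_LS)^{1/2}$. Also $\sum_n(\chi+|\nabla_y\chi|+r|\nabla_x\chi|)\le C$. Hence
$$\sum_n\big(\|Q\|_{L^1}+r\|h\|_{L^1}\big)\le o(1)+Cr$$
uniformly in $r\le1$. Lemma \ref{cz} gives $|\{\Osc_k(\cdot,r)>t\}|\le(o(1)+Cr)/t$, and so
$$\int_Y\Osc_k(y,r)dy\le o(1)+C\sqrt r .$$
Thus the integral over $Y$ of the expression in (G4) is at most $o(1)+C\ep_k$.

The same argument applies to $\chi=\zeta$ and $\Phi=\int\zeta\e_kdx$. For fixed $r<1/2$ we have $(\Phi)_r\to\Theta$ uniformly on $Y$. Letting $k\to\infty$ and then $r\to0$, we see that $\Phi\to\Theta$ in measure on $Y$. Since $\e_k\to0$ locally uniformly off $L$, this gives (G1).
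\end{proof}

We fix such a sequence $y_k$, and write $\tw_k(x,r)$ for $\tw_k((x,y_k),r)$. We pass to subsequences freely. The notation $a_k\ll a_k'$ means $a_k/a_k'\to0$.

\subsection{The bubbles on a slice}

A \emph{frame} is a sequence $(x_k,r_k)$ with $|x_k|\le1$ and $0<r_k\le1$. Its \emph{blow-up} is $u_k((x_k,y_k)+r_kz)$. Suppose that $r_k\to0$. By (G2), the blow-up satisfies
\begin{equation}\label{bu}
\int_{B_R}\e\le C_0\omega r_k^{\ep}R^{m-2},\qquad\int_{B_R}\tr_LS\to0
\end{equation}
for each $R$ and large $k$. In particular it is normalized. By \eqref{stat}, any limit of $\e\,dz$ is invariant under translations in $y$. So it has the form $\sigma\times dy$, with $\sigma(\R^2)\le C_0\lim r_k^\ep$.

By Lemma \ref{reg}, each atom of $\sigma$ has mass at least $\theta_1$, and away from the atoms the blow-up subconverges in $C^1_{loc}$ to a harmonic map $v=v(x)$. Thus $\sigma$ is the sum of $|\nabla v|^2dx$ and finitely many atoms. By \cite{SU}, $v$ extends to a harmonic map on $S^2$, and $E(v)\ge c(N)>0$ unless $v$ is constant. Consequently
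\begin{equation}\label{scale}
\sigma\ne0\quad\Longrightarrow\quad\lim r_k^{\ep_k}\ge c/C_0 .
\end{equation}

\begin{lem}\label{bubbles}
A subsequence has a finite, nonempty, complete family of bubbles $(v^j,(x_k^j,y_k),\lambda_k^j)$, with $x_k^j\to0$ and $1\le\mu_j<\infty$. For a frame with $x_k\to0$ and $r_k\to0$, the atoms of $\sigma$ are exactly the finite limits of $(x_k^j-x_k)/r_k$ for those $j$ with $\lambda_k^j\ll r_k$.
\end{lem}

\begin{proof}
For each bubble choose a compact subset of $\R^2$ which avoids the atoms and carries half of the energy. For distinct bubbles, the corresponding subsets of the slice are disjoint when $k$ is large. Each carries a definite amount of energy, and $\Phi_k(y_k)\le C_0$. So the number of pairwise distinct bubbles is bounded. A family of the largest cardinality, among all subsequences, is complete. We have $x_k^j\to0$ by Lemma \ref{flat}(a), and $\mu_j<\infty$ by \eqref{scale}.

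A bubble with $\lambda_k^j\ll r_k$ and $(x_k^j-x_k)/r_k\to q$ makes the gradient of the blow-up unbounded near $(q,0)$. So $q$ is an atom. Conversely, let $q$ be an atom, and let $D$ be a closed disc about $q$ containing no other atom. For the blow-up, consider
$$\max_{x\in D}\ \rho^{2+\ep-m}\int_{B_\rho(x,0)}\e .$$
For fixed $k$ this is continuous in $\rho$ and tends to $0$ with $\rho$. For fixed $\rho$ its lower limit is at least $\omega\theta_1$. So it equals $\omega\theta_1/2$ for some $\rho=\rho_k\to0$, and the maximum points tend to $q$. Blow up again at these points with the scale $\rho_k$. By maximality the limit measure has no atoms, and it is not zero. We have found a bubble, and by completeness it is not distinct from some member of the family.

The same argument for the frame $(0,1)$ shows that the family is not empty.
\end{proof}

We call a frame with $x_k\to0$ a \emph{neck frame} if, for its blow-up, every limit of $\e\,dz$ has the form $\theta\Ha_L$ with $\theta>0$. Lemma \ref{bubbles} and completeness give the following criterion.
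\begin{itemize}
\item[(N)] Let $\lambda_k^j\ll r_k\le1$. Then $(x_k^j,r_k)$ is a neck frame if and only if none of the sequences $\lambda_k^i+|x_k^i-x_k^j|$ is comparable to $r_k$ along a subsequence.
\end{itemize}

\subsection{The energy of a neck}

We compare the energy of a disc in the slice with the averaged energy of a ball:
$$F_k(x,r)=\int_{|x'-x|<r}\e_k(x',y_k)dx',\qquad \bar F_k(x,r)=\frac1{\omega r^{m-2}}\int_{B_r(x,y_k)}\e_k .$$
Errors will be measured by
$$\Delta_k(r)=\ep_k+r^{1/2}+\int_r^1\Big(\frac rt\Big)^{1/2}W_k(y_k,t)\frac{dt}t .$$
By (G3),
\begin{equation}\label{sum}
\int_{\lambda_k^j}^1\Delta_k(r)\frac{dr}r\le\log\mu_j+2+2C_0+o(1).
\end{equation}
The main estimate of the paper is the following. It is proved in Section 4.

\begin{pro}\label{key}
At a neck frame $(x_k,r_k)$ we have
$$r\partial_rF_k=(\ep_k-\tw_k)\bar F_k+o(\Delta_k).$$
If $N$ is homogeneous, then also $r\partial_rF_k=o(\Delta_k)$.
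\end{pro}

\begin{lem}\label{neck}
Let $\lambda_k^j\ll r_k^-\le r_k^+\le1$. Suppose that $(x_k^j,r_k)$ is a neck frame for every choice of $r_k\in[r_k^-,r_k^+]$. Then
$$\log\frac{F_k(x_k^j,r_k^+)}{F_k(x_k^j,r_k^-)}=\int_{r_k^-}^{r_k^+}\big(\ep_k-\tw_k(x_k^j,r)\big)\frac{dr}r+o(1).$$
If $N$ is homogeneous, both sides tend to $0$.
\end{lem}

\begin{proof}
An asymptotic estimate which holds for every choice of $r_k$ holds uniformly on $[r_k^-,r_k^+]$. This applies in particular to Proposition \ref{key}. On this interval $c\le F,\bar F\le C_0$. The upper bounds come from (G2). The lower bound for $F$ holds because the disc contains the bubble $v^j$, and that for $\bar F$ because $\theta\ge\theta_1$.

We claim that
\begin{equation}\label{FF}
|F-\bar F|\le C\Osc_k(y_k,r)+o(1).
\end{equation}
If $r_k$ is bounded below, both $F$ and $\bar F$ tend to $\Theta$, by (G1). If $r_k\to0$, sum the functions $\phi(x/r_k-n)$ over the boundedly many $n$ with $|n-x_k^j/r_k|<2$. The sum equals $1$ for $|x-x_k^j|\le r_k$ and vanishes for $|x-x_k^j|\ge3r_k$. By Lemma \ref{flat}(a) and \eqref{scale},
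$$\sum_n\Phi_{k,n,r_k}(y_k)=F+o(1),\qquad\sum_n(\Phi_{k,n,r_k})_{r_k}(y_k)=\bar F+o(1).$$
This proves \eqref{FF}.

Since $\partial_rF\ge0$ and $\tw\ge0$, Proposition \ref{key} gives $|\ep-\tw|\le\ep+o(\Delta)$. Using it again, together with \eqref{FF} and $\ep\le\Delta$, we obtain
$$\big|r\partial_r\log F-(\ep-\tw)\big|\le C\ep\Osc_k(y_k,r)+o(\Delta).$$
Integrate against $dr/r$. As $r^\ep$ is bounded below, (G4) and \eqref{sum} show that the integral of the right side tends to $0$. For homogeneous $N$ we also integrate $r\partial_r\log F=o(\Delta)$.
\end{proof}

\subsection{The identity for any number of bubbles}

Put
$$\Gamma_k^i(r)=\int_{\lambda_k^i}^r\big(\ep_k-\tw_k(x_k^i,t)\big)\frac{dt}t .$$
For $\lambda_k^i\le r\le1$ this is at most $\log\mu_i+o(1)$.

\begin{lem}\label{ind}
Let $(x_k^j,r_k)$ be a neck frame with $\lambda_k^j\ll r_k$, and let $I=\{i:\lambda_k^i+|x_k^i-x_k^j|\ll r_k\}$. Then
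$$F_k(x_k^j,r_k)=\sum_{i\in I}\mu_i\exp\big(\Gamma_k^i(r_k)\big)E(v^i)+o(1),$$
and $\liminf\Gamma_k^i(r_k)\ge0$ for $i\in I$. If $N$ is homogeneous, then $\Gamma_k^i(r_k)\to0$ for $i\in I$.
\end{lem}

\begin{proof}
We use induction on the cardinality of $I$. Let $\rho_k=\max_{i\in I}(\lambda_k^i+|x_k^i-x_k^j|)$, and blow up at $(x_k^j,\rho_k)$. At most one index $i_0\in I$ has $\lambda_k^{i_0}$ comparable to $\rho_k$. If there is one, the limit map is a reparametrization of $v^{i_0}$. Otherwise the limit map is constant, and the terms with $i_0$ below are omitted.

By Lemma \ref{bubbles}, the other indices of $I$ split into nonempty groups $I_l$, one for each atom. Each $I_l$ is a proper subset of $I$, because there are at least two atoms when $i_0$ does not exist. If $I=\{j\}$ there are no atoms, and the argument below needs no induction hypothesis.

Choose $j_l\in I_l$, and let $R_k\to\infty$ slowly. By (N), $(x_k^{j_l},\rho_k/R_k)$ is a neck frame with index set $I_l$. The convergence away from the atoms gives
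\begin{equation}\label{vertex}
F_k(x_k^j,R_k\rho_k)=\mu_{i_0}E(v^{i_0})+\sum_lF_k(x_k^{j_l},\rho_k/R_k)+o(1).
\end{equation}
For fixed $R$ and $i\in I$, we have $\tw_k(x_k^i,r)\to0$ uniformly for $\rho_k/R\le r\le R\rho_k$. Indeed, in the blow-up the numerator tends to $0$ by \eqref{bu}. The denominator is bounded below, either by an atom or because $v^{i_0}$ is not constant on any disc. So, if $R_k\to\infty$ slowly enough,
$$\Gamma_k^{i_0}(R_k\rho_k)\to0,\qquad \Gamma_k^i(R_k\rho_k)-\Gamma_k^i(\rho_k/R_k)\to0\quad(i\in I_l).$$
With \eqref{vertex} and the induction hypothesis, this proves the assertions with $R_k\rho_k$ in place of $r_k$.

We may assume $R_k\rho_k\le r_k$. By (N), Lemma \ref{neck} applies on $[R_k\rho_k,r_k]$ with each of the centres $x_k^i$, $i\in I$. At both ends of this interval $F_k(x_k^i,r)-F_k(x_k^j,r)\to0$, by Lemma \ref{flat}(a). Hence, for every $i\in I$,
$$\Gamma_k^i(r_k)-\Gamma_k^i(R_k\rho_k)=\log\frac{F_k(x_k^j,r_k)}{F_k(x_k^j,R_k\rho_k)}+o(1).$$
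The logarithm is bounded, nonnegative and independent of $i$. It tends to $0$ if $N$ is homogeneous. The assertions at $r_k$ follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Lemma \ref{ind} with $r_k=1$. Then $I$ contains all the indices, and $F_k(x_k^j,1)\to\Theta$ by (G1). Along a subsequence $\Gamma_k^i(1)\to\log\mu_i-\tau_i$, and this limit is nonnegative. This gives \eqref{id} and $0\le\tau_i\le\log\mu_i$. The sets $G_k$ are those of Lemma \ref{good}, scaled back.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Part 1) follows from \eqref{id}, and part 3) from the last sentence of Lemma \ref{ind}. For 2) we return to the original scale. Let $s_k\to0$ so slowly that the quantity in 2), multiplied by $s_k^{2-m}$, still tends to $0$. By Chebyshev's inequality we can choose $y_k\in G_k$ with
$$(\alpha_k-1)\int_{D_k}\e_k\log(1+|\nabla u_k|^2)\,dx\to0 .$$
Take a small closed disc on which the convergence to $v^j$ is $C^1$ and $\nabla v^j\neq0$. On the corresponding part of $D_k$ we have $(\alpha_k-1)\log(1+|\nabla u_k|^2)\to\log\mu_j$, and the integral of $\e_k$ is bounded below. Hence $\mu_j=1$.
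\end{proof}

\section{Description of the necks}

In this section we prove Proposition \ref{key}. It is enough to prove it along some subsequence of any given subsequence. We pass to the blow-up of the neck frame and keep the letters $u,\e,S$. Thus $\e\,dz\to\theta\Ha_L$. Put $\delta^2=\Delta_k(r_k)$. By \eqref{scale} and $\ep\le\delta^2$, the first assertion is equivalent to
\begin{equation}\label{goal}
\int_{|x|=1,\,y=0}\e=\ep\theta-\frac1\omega\min_P\int_{B_1}\tr_PS+o(\delta^2).
\end{equation}
The second says that the left side is $o(\delta^2)$. By Lemma \ref{flat}(a), the three explicit terms tend to $0$. So both assertions are trivial if $\delta$ is bounded below. We assume that $\delta\to0$, hence $r_k\to0$, and that $\ep/\delta^2\to\bar\ep$. Since $\ep\le\delta^2$, we have $\delta^\ep\to1$.

Keep only the range $2Rr_k<t<4Rr_k$ and the first term of $W_k$ in the definition of $\Delta_k(r_k)$. For each $R\ge1$ and large $k$ this gives
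\begin{equation}\label{J}
J(B_R)\le CR^{m-1/2}\delta^2,
\end{equation}
with $C$ independent of $R$. The gradient of $u$ tends to $0$ off $L$, and its supremum near any point of $L$ tends to infinity. So the rescaled function $d_k/r_k$ tends to $|x|$ locally uniformly off $L$. The range $r_k<t<2r_k$ and the second term of $W_k$ now give
\begin{equation}\label{U}
\int_U\tr_LS\le C\eta_k\delta^2=o(\delta^2),\qquad U=\{\tfrac52<|x|<\tfrac72,\ |y|<1\}.
\end{equation}

We shall change coordinates three times, by affine maps which tend to the identity. These changes preserve the convergence of $\e\,dz$, and they preserve \eqref{J} up to the constant. The first change makes $g(0)=g_0$, and the other two are rigid motions. We have $b+|\partial g|\le Cr_k\le C\delta^4$ on bounded sets. So from now on
\begin{equation}\label{euc}
\int(\e\dv X-S_{ij}\partial_iX^j)=O(\delta^4),\qquad \tr S=(2+\ep)\e+O(\delta^4)\ \text{ in }L^1_{loc},
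\end{equation}
for each fixed smooth vector field $X$ with compact support.

\medskip\noindent{\bf Step 1. One plane for all radii.}
Let $\ell^i$ be the affine map given by Lemma \ref{flat}(b) for $B_{2^i}$, $i\ge0$. By \eqref{J},
$$\int_{B_{2^i}}|\ell^{i+1}-\ell^i|^2\e\le C2^{i(m+1/2)}\delta^2 .$$
Since $\e\,dz\to\theta\Ha_L$, it follows for large $k$ that
$$|\nabla(\ell^{i+1}-\ell^i)|+2^{-i}|(\ell^{i+1}-\ell^i)(0)|\le C2^{i/4}\delta .$$
We sum these inequalities, use $\tr_{\ell^0}S\le C\tr_{\ell^i}S+C|\nabla(\ell^i-\ell^0)|^2\e$, and move the graph of $\ell^0$ to $L$. For each $R\ge1$ and large $k$ we get
\begin{equation}\label{exc}
\int_{B_R}\big(|x|^2\e+R^2\tr_LS\big)\le CR^{m+1/2}\delta^2,
\end{equation}
with $C$ independent of $R$.

\medskip\noindent{\bf Step 2. The map away from the plane.}
On compact sets disjoint from $L$, \eqref{exc} gives $\int\e=O(\delta^2)$. So $\|\nabla u\|_{L^2}=O(\delta^{1/\alpha})=O(\delta)$ there. Fix $z_*\notin L$. By Lemma \ref{reg} and \eqref{eq}, $(u-u(z_*))/\delta$ subconverges in $C^1_{loc}(\R^m\setminus L)$ to a harmonic function $V$ with values in $\R^K$. Since $\delta^\ep\to1$ and $b/\delta\to0$,
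\begin{equation}\label{conv}
\delta^{-2}\e\to|\nabla V|^2,\qquad\delta^{-2}S_{ij}\to2\,\partial_iV\cdot\partial_jV,\qquad\delta^{-1}w\nabla u\to\nabla V
\end{equation}
locally uniformly off $L$. These limits are the same in all our coordinate systems.

By \eqref{U}, $\nabla_yV=0$ on $U$. As $V$ is analytic on the connected set $\R^m\setminus L$, it depends only on $x$. By \eqref{exc}, $\int_{|x|<R}|x|^2|\nabla V|^2dx\le CR^{5/2}$ for $R\ge1$. In the Fourier expansion of $V$, finiteness of this integral excludes the negative powers of $|x|$, and its growth excludes the positive powers. Hence
$$V=\vec a\log|x|+\text{const},\qquad\vec a\in\R^K .$$

\medskip\noindent{\bf Step 3. The centre of mass is affine.}
By \eqref{exc} and the Cauchy--Schwarz inequality, $\delta^{-1}x\,\e\,dz$ subconverges to $\theta f(y)\Ha_L$, where $f:\R^{m-2}\to\R^2$ satisfies $\int_{|y|<R}|f|^2\le CR^{m+1/2}$ for $R\ge1$.

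In the rest of this section, $\chi=\chi(|x|)$ is a compactly supported cut-off function with $0\le\chi\le1$ and $\chi=1$ near $0$, and $\psi\in C_c^\infty(\R^{m-2})$. Let $Z(y)$ be a smooth vector field on $\R^{m-2}$ with compact support, and take $X=\chi x^iZ$ in \eqref{euc}. The terms which contain $\nabla\chi$ or the $yy$-block of $S$ are $O(\delta^2)$, by \eqref{exc}. Therefore
\begin{equation}\label{mixed}
\delta^{-1}\int\chi\,S(\partial_{x^i},Z)\to\theta\int f^i\dv Z\,dy .
\end{equation}
The field $X=\chi\psi\,\partial_{x^i}$ gives $\int\chi S(\partial_{x^i},\nabla\psi)=O(\delta^2)$. Taking $Z=\nabla\psi$ in \eqref{mixed}, we see that $f$ is harmonic. It grows at most like $|y|^{5/4}$, so it is affine.

Move the graph of $\delta f$ to $L$ by a rigid motion within $O(\delta)$ of the identity. This preserves \eqref{exc} up to the constant. In the new coordinates $f=0$.

\medskip\noindent{\bf Step 4. The energy does not spread around its centre.}
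We claim that, for $R\ge1$ and $0<s<1$,
\begin{equation}\label{spread}
\limsup_{k\to\infty}\ \delta^{-2}\int_{|x|<s/2,\,|y|<R}|x|^2\e\le C(R)\,s .
\end{equation}
Cover the region of integration by balls $B\subset B_{R+1}$ of radius $s$, centred on $L$, with overlap bounded in terms of $m$. By \eqref{J}, $\sum_BJ(B)\le C(R)\delta^2$. So the affine maps $\ell_B$ of Lemma \ref{flat}(b) satisfy
\begin{equation}\label{small}
\sum_B\int_B|x-\ell_B|^2\e\le C(R)\,s\,\delta^2 .
\end{equation}
By \eqref{exc} and \eqref{small}, each $\ell_B/\delta$ is bounded as $k\to\infty$. Along a subsequence which realizes the upper limit in \eqref{spread}, it converges to an affine map $\bar\ell_B$. Since $f=0$, the measures $\delta^{-1}(x-\ell_B)\e\,dz$ converge to $-\theta\bar\ell_B\Ha_L$. By the Cauchy--Schwarz inequality,
$$\lim\delta^{-2}\int_B|\ell_B|^2\e=\theta\int_{B\cap L}|\bar\ell_B|^2\le\liminf\delta^{-2}\int_B|x-\ell_B|^2\e .$$
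Now \eqref{spread} follows from \eqref{small} and $|x|^2\le2|x-\ell_B|^2+2|\ell_B|^2$.

\medskip\noindent{\bf Step 5. The Pohozaev identity.}
Let $\nu$ be a limit of the measures $\delta^{-2}\tr_LS\,dz$. By Step 2 it is supported on $L$. Take $X=\psi\chi\,(x,0)$ in \eqref{euc}, with $\chi$ supported in $\{|x|<s/2\}$. Writing $\partial_r=x/|x|$, we get
$$\int\psi\chi\,(\tr_LS-\ep\e)+\int\psi\,|x|\chi'\big(\e-S(\partial_r,\partial_r)\big)=\int\chi\,S(x,\nabla\psi)+O(\delta^4).$$
Divide by $\delta^2$. By \eqref{conv}, the second integral tends to $2\pi|\vec a|^2\int\psi\,dy$. We have
$$|S(x,\nabla\psi)|\le C|\nabla\psi|\,(|x|^2\e)^{1/2}(\tr_LS)^{1/2}.$$
So by \eqref{exc} and \eqref{spread}, the right side is in the limit at most $C(\psi)\sqrt s$ in absolute value. Letting $s\to0$, we obtain
\begin{equation}\label{poh}
\nu=(\bar\ep\theta-2\pi|\vec a|^2)\,\Ha_L .
\end{equation}

\medskip\noindent{\bf Step 6. The proof of \eqref{goal}.}
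In the present coordinates the original unit ball is an ellipsoid $B'$ which tends to $B_1$. Consider the matrix $\int_{B'}S$. By Lemma \ref{flat}(a), its $xx$-block tends to $\omega\theta$ times the identity. By \eqref{poh}, its $yy$-block has trace
$$\omega(\bar\ep\theta-2\pi|\vec a|^2)\delta^2+o(\delta^2).$$
Its mixed block is $o(\delta)$, by \eqref{mixed} with $f=0$. Here we may replace the characteristic function of $B'$ by a smooth cut-off, because the integral of a mixed entry over a bounded set $\Omega'$ is at most $C\delta(\int_{\Omega'}\e)^{1/2}$.

The minimum of $\tr_P\int_{B'}S$ is the sum of the $m-2$ smallest eigenvalues. It is at most the trace of the $yy$-block. By Young's inequality, the matrix dominates the block diagonal matrix made of half the $xx$-block and of the $yy$-block minus $o(\delta^2)$. So the minimum equals the trace of the $yy$-block, up to $o(\delta^2)$. Returning to the original coordinates multiplies each eigenvalue by $1+o(1)$. Hence the right side of \eqref{goal} is $2\pi|\vec a|^2\delta^2+o(\delta^2)$. By \eqref{conv}, so is the left side.

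\medskip\noindent{\bf Step 7. Homogeneous targets.}
It remains to show that $\vec a=0$ when $N$ is homogeneous. We may assume that $u\to q\in N$ locally uniformly off $L$, and then $\vec a\in T_qN$. For a Killing field $\xi$ of $N$ we have $\dv_g(w\langle\nabla u,\xi(u)\rangle)=0$. Test this with $\psi\chi/\delta$, where $\chi$ is supported in $\{|x|<s\}$. By \eqref{conv}, the term with $\nabla\chi$ tends to $-2\pi\langle\vec a,\xi(q)\rangle\int\psi\,dy$. The term with $\nabla\psi$ is bounded by
$$C\Big(\int_{\operatorname{supp}\psi\chi}w\Big)^{1/2}\Big(\delta^{-2}\int_{\operatorname{supp}\psi\chi}\tr_LS\Big)^{1/2}+o(1)\le C(\psi)s+o(1),$$
by \eqref{exc} and H\"older's inequality for $w=\e^{1-1/\alpha}$. Letting $s\to0$ gives $\langle\vec a,\xi(q)\rangle=0$. The Killing fields span $T_qN$, so $\vec a=0$. This completes the proof of Proposition \ref{key}. \hfill$\Box$

\section{Examples and some comments}

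\subsection{The proof of Theorem \ref{ex}}

Let $T^{m-2}=(\R/2\pi\mathbb Z)^{m-2}$. Give $N=(\R/2\pi\mathbb Z)\times S^2$ the metric $d\xi^2+f(\xi)^2g_{S^2}$, with $f(\xi)=2-\cos\xi$. Write the round metric of the domain sphere as $\varrho^2(dt^2+d\vartheta^2)$, with $\varrho=1/\cosh t$. Thus $e^{-t}\le\varrho\le2e^{-t}$ for $t\ge0$. We look for maps of the form
\begin{equation}\label{ans}
u(t,\vartheta,y)=\Big(\xi(t),\ \big(e^{i(\vartheta+ny^1)}\sin\varphi(t),\ \cos\varphi(t)\big)\Big),\qquad n\in\mathbb N .
\end{equation}
Put $H=\dot\varphi^2+\sin^2\varphi$ and $Q=\dot\xi^2+f(\xi)^2(H+n^2\varrho^2\sin^2\varphi)$, so that $|\nabla u|^2=\varrho^{-2}Q$. The integral of $\e-1$ over the half $t\ge0$ of $S^2\times\{y\}$ is $2\pi I$, where
$$I=\int_0^\infty\varrho^2\big[(1+\varrho^{-2}Q)^\alpha-1\big]dt .$$
The integrand of $I$ is at least $Q$, and also at least $\varrho^{-\ep}Q^\alpha$.

Given $\mu$ and $\tau$, set
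$$\beta=4(\mu-1)(\mu e^{-\tau}-1)\in[0,4(\mu-1)^2],\qquad\Psi(s)=4s+\frac{\beta s}{s-1}.$$
Then $\Psi$ is strictly increasing on $[\mu,\infty)$, and $\Psi(\mu)=4\mu^2e^{-\tau}$. Take any $\alpha_k>1$ with $\alpha_k\to1$. Choose integers $n$ with $n^\ep\to\mu$, and numbers $l\ge0$ in $2\pi\mathbb Z$ with $\ep l^2\to\beta$. If $\beta=0$, take $l=0$.

We minimize $I$ among the continuous paths $(\xi,\varphi):[0,\infty]\to\R^2$ which are locally absolutely continuous on $[0,\infty)$, satisfy
$$(\xi,\varphi)(0)=(l,\pi),\qquad\varphi(\infty)=0,$$
and avoid the open set $\mathcal O=\{|\xi|>1,\ |\sin\varphi|>\frac12\}$. For fixed $k$, a bound on $\int\varrho^{-\ep}Q^\alpha$ gives equicontinuity on $[0,\infty]$. The integrand is convex in the derivatives, so a minimizer exists. We shall show that it does not touch $\overline{\mathcal O}$ when $k$ is large.

\medskip\noindent{\bf The upper bound.}
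By truncating $2\arctan e^{-t}$, choose Lipschitz functions $\varphi_R$, equal to $\pi$ for $t\le-R$ and to $0$ for $t\ge R$, with $\int(\dot\varphi_R^2+\sin^2\varphi_R)\to4$ as $R\to\infty$. Consider the admissible path
$$\xi(t)=l\,\frac{(e^{-\ep t}-n^{-\ep})_+}{1-n^{-\ep}},\qquad\varphi(t)=\varphi_R(t-\log n-2R).$$
For fixed $R$ the function $Q$ is bounded uniformly in $k$. Hence $I\le(1+o(1))\int e^{\ep t}Q\,dt$. We have
$$\int e^{\ep t}\dot\xi^2dt=\frac{\ep l^2}{1-n^{-\ep}}\to\frac{\beta\mu}{\mu-1},\qquad\int n^2\varrho^2\sin^2\varphi\,dt\le2e^{-2R}.$$
On the support of $H$ we have $\xi=0$ and $e^{\ep t}\to\mu$. Letting $k\to\infty$ and then $R\to\infty$, we find that the minimizers satisfy $\limsup I\le\Psi(\mu)$.

\medskip\noindent{\bf The lower bound.}
For a minimizer, let $T$ be the first time at which $|\sin\varphi|=1$. Then $|\xi(T)|\le1$. Since $\int Q\le C$, we have $|\sin\varphi|\ge\frac12$ on $[T,T+c]$ for some fixed $c>0$. The bounds on $\int Q$ and $\int\varrho^{-\ep}Q^\alpha$ therefore give $n\varrho(T)\le C$ and $e^{\ep T}\le C$. Along a subsequence,
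$$e^{\ep T}\to\mu'\in[\mu,\infty),$$
and $(\xi,\varphi)(T+\cdot)$ converges locally uniformly and weakly in $W^{1,2}_{loc}(\R)$ to a path $(\xi_\infty,\varphi_\infty)$. Its function $H_\infty$ is integrable, so $\sin\varphi_\infty\to0$ at $\pm\infty$. Hence
$$\int_\R H_\infty\ge2\int_\R|\dot\varphi_\infty\sin\varphi_\infty|\ge4 .$$
Equality forces $|\dot\varphi_\infty|=|\sin\varphi_\infty|$, and then $\sin\varphi_\infty$ never vanishes.

On $[0,T+R]$ we use the inequality $Q^\alpha\ge\ep^\ep(Q-\ep^2)$. Since $\ep^2\int_0^{T+R}e^{\ep t}dt\to0$, we get
\begin{equation}\label{low}
I\ge\int_0^{T+R}e^{\ep t}Q\,dt+\int_{T+R}^\infty Q\,dt-o(1).
\end{equation}
By the Cauchy--Schwarz inequality,
$$\int_0^Te^{\ep t}\dot\xi^2dt\ge\frac{\ep(l-1)_+^2}{1-e^{-\ep T}}\to\frac{\beta\mu'}{\mu'-1}.$$
Therefore
$$\Psi(\mu)\ge\limsup I\ge\frac{\beta\mu'}{\mu'-1}+\mu'\int_\R f(\xi_\infty)^2H_\infty+\lim_{R\to\infty}\limsup_{k\to\infty}\int_{|t-T|>R}H\ge\Psi(\mu').$$
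So $\mu'=\mu$, and equality holds throughout. In particular $\int H_\infty=4$ and $f(\xi_\infty)\equiv1$. As $|\xi_\infty(0)|\le1$, this gives $\xi_\infty\equiv0$. The argument applies to every subsequence, so
\begin{equation}\label{sharp}
I\to\Psi(\mu),\qquad e^{\ep T}\to\mu,\qquad\lim_{R\to\infty}\limsup_{k\to\infty}\int_{|t-T|>R}H=0 .
\end{equation}
For fixed $t_0$ we have $|\xi(t_0)-l|\le C\sqrt{t_0}$. So the same lower bound holds for the part of $I$ over $[t_0,\infty)$, and the part over $[0,t_0]$ tends to $0$.

\medskip\noindent{\bf The minimizers are $\alpha$-harmonic.}
We have $|\frac d{dt}\sin^2\varphi|\le H$, and $\sin\varphi=0$ at $t=0$ and $t=\infty$. By \eqref{sharp} there is $R$ such that $|\sin\varphi|\le\frac14$ for $|t-T|\ge R$ and large $k$. For $|t-T|\le R$ we have $\xi\to0$ uniformly. So the path stays at a positive distance from $\mathcal O$, and it minimizes $I$ among all uniformly close paths with the same boundary conditions.

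Extend the path by $(\xi,\varphi)(-t)=(2l-\xi(t),2\pi-\varphi(t))$. Then \eqref{ans} defines a H\"older continuous map $u_k\in W^{1,2\alpha}(M,N)$. Consider the compact group generated by the translations in $(\vartheta,y)$ and the reflections $(\vartheta,y)\mapsto(-\vartheta,-y)$ and $t\mapsto-t$. Let it act isometrically on $N$ as follows. The translations act by the rotations in \eqref{ans}, and the first reflection by complex conjugation. The second reflection acts by $\xi\mapsto-\xi$ together with the rotation through $\pi$.

The map $u_k$ is equivariant. Every continuous equivariant map close to $u_k$ has the form \eqref{ans}, with the same boundary conditions. So the first variation of $E_\alpha$ vanishes on continuous equivariant $W^{1,2\alpha}$ fields. By averaging over the group, it vanishes on all continuous $W^{1,2\alpha}$ fields. Thus $u_k$ is a H\"older continuous weak solution. Such solutions are $C^{1,\gamma}$ by the standard comparison argument (see \cite[Section 3]{HL}), and hence smooth, since the system is nondegenerate.

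\medskip\noindent{\bf The bubble.}
By \eqref{sharp} and the sentences following it, $u_k$ subconverges to a constant away from $\Sigma=\{\text{poles}\}\times T^{m-2}$, and
$$\Theta=2\pi\Psi(\mu)=8\pi\mu^2e^{-\tau}.$$
On a slice, $|\nabla u_k|$ is rotationally symmetric. If a bubble had $|x_k|/\lambda_k\to\infty$, its rotations would give infinitely many distinct bubbles. So every bubble can be centred at the pole. On a bubble $\sin\varphi$ cannot vanish identically, because a harmonic sphere with values in a closed geodesic is constant. By \eqref{sharp}, $\log\lambda_k+T$ is therefore bounded.

Hence there is exactly one bubble. It has the profile $(0,\varphi_\infty)$, so $E(v^1)=8\pi$, and $\mu_1=\lim e^{\ep T}=\mu$. Now \eqref{id} gives $\tau_1=\tau$.

Finally, let $\tau=\log\mu$. Then $l=0$, and minimality forces $\xi\equiv0$. So $u_k$ is an $\alpha_k$-harmonic map into the unit sphere $\{\xi=0\}$. \hfill$\Box$

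\subsection{Comments}

\begin{rem}
On closed surfaces, a bound on $E(u_k)$ implies a bound on $E_{\alpha_k}(u_k)$ \cite{DL}. This fails for $m\ge3$, so \eqref{hyp} cannot be weakened in that way. Indeed, in the examples with $\tau=\log\mu$, \eqref{low} gives
$$\limsup\int_0^\infty Q\,dt\le4\mu-4(\mu-1)=4 .$$
So the Dirichlet energies have a limiting bound independent of $\mu$, while $\Theta=8\pi\mu$. A diagonal sequence with $\mu\to\infty$ has bounded Dirichlet energy and unbounded $\alpha$-energy.
\end{rem}

We have treated only smooth maps, and only the energy of the necks. Li and Wang also computed the length of the neck on a surface: for one bubble with $\nu^1=\lim(\lambda_k^1)^{-\sqrt{\alpha_k-1}}<\infty$, it is $\sqrt{E(v^1)/\pi}\,\log\nu^1$. Our method does not give the length, since \eqref{sum} controls the integral of $\Delta_k$ but not that of $\Delta_k^{1/2}$.

\medskip\noindent{\bf Problem.} Let $m\ge3$, and suppose that a typical slice carries one bubble, with $\nu^1<\infty$. Is the length of its neck at most $\sqrt{E(v^1)/\pi}\,\log\nu^1$?

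\end{document}
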